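\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{df}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{oss}[teo]{Remark}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{Question}[teo]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\gc}{\mathfrak{c}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\Ga}{\Gamma}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\GQ}{\Gal(\bar{\Q}/\Q)}

\title[Fundamental groups of conjugate surfaces]{Prescribing the fundamental groups of all the Galois conjugates of a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

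\begin{document}

\begin{abstract}
To a Belyi function of genus zero with a set of marked vertices we associate a smooth projective surface. It is simply connected if two marked vertices are adjacent, and it has an infinite hyperbolic fundamental group if the marked vertices are sufficiently sparse.

We deduce that, for every number field $K$, the fundamental groups of a surface over $K$ can be prescribed independently at the archimedean places, out of an infinite list consisting of the trivial group and of pairwise non commensurable hyperbolic groups. In particular, every $\s\in\GQ$ other than the identity and complex conjugation carries some simply connected surface to a surface with infinite fundamental group. We also determine all the possible patterns of isomorphisms among the fundamental groups of the conjugates of a surface.
\end{abstract}

\maketitle

\section*{Introduction}

Serre \cite{serre} found in 1964 that a variety $X$ over $\bar{\Q}\subset\C$ and its conjugate $X^\s$ by an element $\s\in\GQ$ may have different fundamental groups. This cannot happen if $\s$ is the identity or complex conjugation $\gc$. Bauer, Catanese and Grunewald \cite{bcg} proved that it does happen, for a suitable surface $X$, whenever $\s\neq1$ is not conjugate to $\gc$. Gonz\'alez-Diez and Jaikin-Zapirain \cite{gj} extended this to every $\s\neq 1,\gc$, using Beauville surfaces. Further examples are in \cite{gjt} and \cite{ms}.

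The surfaces of \cite{bcg} and \cite{gj} are isogenous to a product, so the groups $\pi_1(X)$ and $\pi_1(X^\s)$ are still commensurable. We show that each such $\s$ can change the fundamental group far more drastically. By a \emph{surface} we mean, unless otherwise stated, a smooth projective geometrically connected surface. Hyperbolic groups are meant in the sense of Gromov.

\begin{teo}\label{each}
For every $\s\in\GQ\setminus\{1,\gc\}$ there is a simply connected surface of general type $X$ over $\bar{\Q}$ such that $\pi_1(X^\s)$ is an infinite hyperbolic group.
\end{teo}

Our main result controls all the conjugates at once. If $X$ is defined over a number field $K$ and $\tau\colon K\to\C$ is an embedding, we write $X_\tau$ for the resulting complex variety. Its homeomorphism type depends only on the archimedean place $v=\{\tau,\bar\tau\}$, and we also write $X_v$.

\begin{teo}\label{main}
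Let $K$ be a number field. There are pairwise non isomorphic infinite hyperbolic groups $G_1,G_2,\dots$, without nontrivial finite quotients, with the following property. Set $G_0=\{1\}$, and choose an arbitrary integer $i(v)\geq0$ for each archimedean place $v$ of $K$. Then there is a surface $X$ over $K$, with ample canonical bundle, such that
$$\pi_1(X_v)\cong G_{i(v)}\qquad\text{for all } v.$$
\end{teo}

Having no proper subgroups of finite index, the groups $G_i$ are pairwise non commensurable. The theorem shows that the evident restrictions on the following patterns are the only ones.

\begin{teo}\label{patterns}\
\begin{enumerate}
\item A subset $\Sigma\subset\GQ$ is of the form $\{\s\mid \pi_1(X^\s)=1\}$, for some surface $X$ over $\bar{\Q}$, if and only if it is open and closed and $\gc\Sigma=\Sigma$.
\item An equivalence relation on $\GQ$ is of the form $\pi_1(X^\s)\cong\pi_1(X^{\s'})$, for some surface $X$ over $\bar{\Q}$, if and only if its classes are open and stable under left multiplication by $\gc$.
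\end{enumerate}
\end{teo}

It was also proved in \cite{bcg} that $\GQ$ acts faithfully on the set $\pi_0(\mathfrak M)$ of connected components of the moduli space of surfaces of general type. This can now be sharpened.

\begin{cor}\label{moduli}
The set of components of $\mathfrak M$ which parametrize simply connected surfaces has stabilizer exactly $\{1,\gc\}$. Hence $\GQ$ acts faithfully on the set of components which parametrize surfaces with trivial algebraic fundamental group.
\end{cor}

Since conjugation preserves the profinite completion of $\pi_1$, these results require projective groups which are far from residually finite. The first non residually finite ones are due to Toledo \cite{toledo}. Recently Hu and Wu \cite{hw} constructed surfaces with infinite fundamental group and trivial profinite completion, and a non residually finite hyperbolic group is constructed in \cite{oa}. We do not use these works. The point here is that the places where the group is trivial can be chosen at will, over any number field.

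The method is the following. We pull back the pencil of conics through four points by a Belyi function $\beta$, and we impose local relations in the fibres over a set $A$ of vertices of the dessin of $\beta$. The relations are algebraic, but their effect depends on the distances between the points of $A$, which are not Galois invariant. If two points of $A$ are adjacent, the group collapses. If they are far apart, the group is a long Dehn filling of a branched covering of Picard's ball quotient.

Several ingredients come from earlier work. Projective groups defined by killing powers of vanishing cycles were studied by Bogomolov and Katzarkov \cite{bk}, and fillings of complex hyperbolic cusps by Hummel and Schroeder \cite{hs}. The Dehn filling theorem for groups is due to Osin \cite{osin2} and to Groves and Manning \cite{grm}, see also \cite{dgo}. We need it with a universal constant, and we include a proof modelled on the area argument of Agol \cite{agol} and Lackenby \cite{lack}.

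In the first two sections we construct marked Belyi functions which are sparse for one embedding of a number field, and have two adjacent marked vertices for all the others. The third section treats Dehn fillings. In the fourth and fifth we define and study the associated groups, and in the last one we prove the theorems above.

\section{Plane trees with two marked vertices}\label{trees}

If the finite critical values of a nonconstant polynomial $\psi$ lie in $\{0,1\}$, then $T_\psi:=\psi^{-1}([0,1])$ is a tree with vertex set $\psi^{-1}(\{0,1\})$. The Galois action on these trees is faithful, by a theorem of Lenstra (see \cite{schneps}). We need a quantitative variant, which we obtain by following two points through Belyi's algorithm \cite{belyi}.

\begin{lem}\label{fold}
Let $\rho_0<\rho_1<\dots<\rho_m$ be rational numbers, $m\geq2$. There is $g\in\Q[z]$ with critical values in $\{0,1\}$ which sends all the $\rho_i$ into $\{0,1\}$ and maps $[\rho_0,\rho_1]$ homeomorphically onto $[0,1]$.
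\end{lem}

\begin{proof}
For $i,j\geq1$ let $q_{ij}$ be the multiple of $z^i(1-z)^j$ which takes the value $1$ at $i/(i+j)$. Its critical values lie in $\{0,1\}$, and it maps $[0,1]$ onto itself. If $i$ is odd, it also maps $(-\infty,0]$ homeomorphically onto itself.

We may assume that $\rho_1=0$ and $\rho_m=1$. We apply successively polynomials $q_{ij}$ with $i$ odd; this never increases the number of our points lying in $(0,1)$. If such a point $\rho$ has odd numerator $i$ and denominator $i+j$, then $q_{ij}$ decreases this number. If its numerator is even, then $q_{12}=\frac{27}{4}z(1-z)^2$ lowers its $2$-adic valuation by $2$, so after finitely many steps the numerator is odd.

We are eventually left with three points $\rho<0<1$, and $[\rho_0,\rho_1]$ has been mapped homeomorphically onto $[\rho,0]$. An affine map sends these three points to $0,\ i/(i+j),\ 1$ for some $i,j$, and we finish with $q_{ij}$.
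\end{proof}

\begin{prop}\label{tree}
Let $k\subset\R$ be a number field, with inclusion $\iota\colon k\to\C$, and let $R\in\N$. There are a polynomial $\psi\in\Q[z]$, of degree divisible by $3$ and with critical values in $\{0,1\}$, and two vertices $a,a'\in k$ of $T_\psi$, such that
\begin{enumerate}
\item the arc of $T_\psi$ from $a$ to $a'$ has more than $R$ edges;
\item $\tau(a)$ and $\tau(a')$ are adjacent for every embedding $\tau\neq\iota$ of $k$.
\end{enumerate}
\end{prop}

\begin{proof}
For a monic polynomial $P$ set $P^\sharp(y)=\prod_c(y-P(c))$, where $c$ runs over the roots of $P'$ with multiplicity. Iterating until the degree is one, put
$$h_P=P^{\sharp\cdots\sharp}\circ\dots\circ P^{\sharp\sharp}\circ P^\sharp,\qquad \Phi_P=h_P\circ P .$$
For $P$ of fixed degree these are monic polynomials which depend continuously on $P$. If $P\in\Q[z]$, they have rational coefficients, and the critical values of $\Phi_P$ are rational. Note also that $h_{P-r}(y)=h_P(y+r)$ and $\Phi_{P-r}=\Phi_P$ for a constant $r$.

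Let $m=[k:\Q]$. Choose a monic $P_0\in\Q[z]$ with simple roots, of which at least $m+1$ are real and at least $m$ are not. After subtracting a small rational constant from $P_0$, we may assume that $s_0:=h_{P_0}(0)$ is not a critical value of $\Phi_{P_0}$. Choose distinct roots $\rho_\tau$ of $P_0$, indexed by the embeddings of $k$, with $\rho_{\bar\tau}=\overline{\rho_\tau}$, and a further real root $\rho'$.

Let $\e$ run through positive rational numbers tending to $0$. Since $k$ is dense in $k\otimes\R$, we can choose $a,\theta\in k$, depending on $\e$, so that
$$\tau(a)\to\rho_\tau\ \text{ for all }\tau,\qquad \tau(\theta)\to \frac1{P_0'(\rho_\tau)}\ \text{ for }\tau\neq\iota,\qquad \e\theta\to\rho'-\rho_\iota .$$
Put $a'=a+\e\theta$. For small $\e$ the $2m$ numbers $\tau(a),\tau(a')$ are distinct. So there is a unique $Q$ of degree $<2m$ such that $P:=P_0+Q$ takes the value $0$ at every $\tau(a)$ and the value $\e$ at every $\tau(a')$. By uniqueness $Q\in\Q[z]$.

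The values of $Q$ at the points $\tau(a)$ and at $a'$ tend to $0$. For $\tau\neq\iota$, so does
$$\frac{Q(\tau a')-Q(\tau a)}{\tau a'-\tau a}=\frac1{\tau(\theta)}-\frac{P_0(\tau a')-P_0(\tau a)}{\tau a'-\tau a}.$$
These $2m$ linear forms in $Q$ converge to those of a Hermite interpolation problem, which are independent. Therefore $P\to P_0$.

Set $\Phi=\Phi_P$, $s=h_P(0)$ and $s'=h_P(\e)$. The rational numbers $s,s'$ tend to $s_0$, and they are distinct for small $\e$ because $h_{P_0}'(0)\neq0$. On a fixed small disc around $s_0$ the inverse branches of $\Phi$ exist and converge to those of $\Phi_{P_0}$. Hence we can fix $\e$ so small that:
\begin{itemize}
\item $\tau(a)$ and $\tau(a')$ lie on the same branch if and only if $\tau\neq\iota$;
\item $\eta:=(s'-s)^6$ is smaller than $(c-s)^6$ for each critical value $c$ of $\Phi$.
\end{itemize}
Apply Lemma \ref{fold} to the set formed by $0$, $\eta$, the numbers $(c-s)^6$, and $R$ further rational numbers between $\eta$ and the least $(c-s)^6$. With the resulting $g$ put
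$$\psi=g\bigl((\Phi-s)^6\bigr).$$
Its critical values lie in $\{0,1\}$. The segment between $s$ and $s'$ is an edge of the tree $T'$ of $g((z-s)^6)$, and its lifts under $\Phi$ are edges of $T_\psi$. This proves (2).

Suppose that the arc from $a$ to $a'$ contains no critical point of $\Phi$. Then $\Phi$ maps it to $T'$ in a locally injective, hence injective, way. So it is a lift of the segment between $s$ and $s'$, and $a,a'$ lie on the same branch, a contradiction. Thus its image in $T_g$ contains the arc from $0$ to some $(c-s)^6$. Since $T_g$ is invariant under complex conjugation, this last arc is the real segment, and it passes through the $R$ additional vertices. This proves (1).
\end{proof}

\section{Marked Belyi functions and their conjugates}\label{marked}

Let $\beta\colon\PP^1\to\PP^1$ be a rational function with critical values in $\{0,1,\infty\}$. The preimage of $\PP^1(\R)$ triangulates the source, with vertex set $V=\beta^{-1}(\{0,1,\infty\})$. We denote by $e(b)$ the ramification index at $b\in V$. We identify each of the two half planes of the target conformally with a Euclidean equilateral triangle of side $1$, and we pull back this flat metric by $\beta$.

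\begin{df}
A \emph{marked Belyi function} is a pair $(\beta,A)$, where $A\subset V$ contains every vertex with $3\nmid e(b)$ and at least one vertex with $e(b)=1$, and where $|A|\geq6$ is a multiple of $3$. We say that it is
\begin{enumerate}
\item \emph{tight}, if two points of $A$ are joined by an edge;
\item \emph{$R$-sparse}, if every loop of length $\leq R$ in the source lies in a simply connected open set containing at most one point of $A$.
\end{enumerate}
It is defined over $k$ if the function $\beta$ and the finite set $A$ are.
\end{df}

\begin{prop}\label{switch}
Given integers $R,M\geq1$, there is a number field $L\subset\R$ with the following property. For every number field $k$ with $L\subset k\subset\R$ there is an $R$-sparse marked Belyi function, defined over $k$ and of degree divisible by $3M$, whose conjugate by each embedding $\tau\neq\iota$ of $k$ is tight.
\end{prop}

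\begin{proof}
\emph{Step 1: a Latt\`es map.} Let $\hol=\Z[\omega]$, with $\omega=e^{2\pi i/3}$, and let $E$ be the elliptic curve $y(y-1)=x^3$. Write $E(\C)=\C/\sqrt{-3}\,\hol$. The fixed points $0,\pm1$ of $\mu_3$ are the three rational points with $y\in\{\infty,0,1\}$. After multiplying the coordinate $w$ of $\C$ by a cube root of unity, complex conjugation is $w\mapsto\bar w$. The function $y$ is the quotient map by $\mu_3$, and the preimage in $\C$ of $\PP^1(\R)$ is the grid of unit triangles with vertex set $\hol$.

Take $n=l!$, with $l$ large in terms of $R$ and $M$. Multiplication by $n$ on $E$ induces a Belyi function $\lambda\in\Q(y)$ of degree $n^2$. Put $\gn=n\sqrt{-3}\,\hol$. The source of $\lambda$, with its flat metric, is $B=(\C/\gn)/\mu_3$, and its vertices are the images of the elements of $\hol/\gn$. The three \emph{corners} $0,\pm n$ have $e=1$, and all the other vertices have $e=3$. The corner $0$ is the point $y=\infty$.

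The ring $\hol/\gn$ is the $\gn$-torsion of $E$. An element of $\GQ$ acts on it additively and normalizes $\mu_3$, so it acts by $w\mapsto uw$ or by $w\mapsto u\bar w$, with $u$ a unit. We have $u\notin-\mu_3$, since the points $\pm n$ are rational. Let $D$ be the group of order $6$ generated by $\mu_3$ and $w\mapsto\bar w$. Let $\mathcal G$ be the open subgroup of those $\s$ which act on $\hol/\gn$ as an element of $D$, and let $L$ be its fixed field. It is real, because $\gc\in\mathcal G$. If $\s\notin\mathcal G$, then $\s^{-1}(1)$ is a unit of $\hol/\gn$ which is not in $\mu_6$.

\emph{Step 2: marked vertices for $\lambda$.} A unit $\delta\notin\mu_6$ is at distance $>10R$ from $0$ in $\C/\gn$. Indeed, an element of $\hol\setminus\mu_6$ of norm $\leq100R^2\leq l$ is not prime to $n$. Moreover the number of units is
$$3n^2\prod_{\mathfrak p\mid n}(1-1/N\mathfrak p)=o(n^2)\qquad(l\to\infty),$$
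because the zeta function of $\Q(\omega)$ has a pole at $1$.

We construct a $D$-invariant subset of $\hol/\gn$ whose points have mutual distances $>10R$. Start with $\{0,\pm n\}\cup\mu_3\cdot\frac n2$. For each unit $\delta\notin\mu_6$ in turn, add the $D$-orbits of $p$ and $p+\delta$, for a suitable $p$. To see that this is possible we count the excluded values of $p$, with constants depending only on $R$. Proximity to the points already chosen excludes $o(n^2)$ values. Proximity among the twelve new points is avoided if, for each $g\in D\setminus\{1\}$, the element $gp-p$ avoids $O(1)$ values. The kernel of $p\mapsto gp-p$ has order $3$ for a rotation and $3n$ for a reflection, so this excludes $O(n)$ values. As $|\hol/\gn|=3n^2$, a suitable $p$ exists for large $l$.

Remove $\mu_3\cdot\frac n2$ from the final set, and let $A_0\subset B$ be the image of what remains. It contains the corners and it is defined over $L$. If $\s\notin\mathcal G$, then $\s(A_0)$ contains two adjacent vertices: for $\delta=\s^{-1}(1)$ we have $\s(p+\delta)=\s(p)+1$.

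Let $b_0,b_1\in B$ be the images of $\frac n2$ and $\frac n2+1$. They belong to $L$, and the real segment between them is an edge.

\emph{Step 3: the marked Belyi function.} Take $\psi,a,a'$ from Proposition \ref{tree}, with $2R$ in place of $R$, and put
$$\varphi=b_0+(b_1-b_0)\psi,\qquad \beta=\lambda\circ\varphi,\qquad A=\varphi^{-1}(A_0)\cup\{a,a'\}.$$
The map $\varphi$ is branched only over the vertices $b_0,b_1,\infty$ of $\lambda$, so $\beta$ is a Belyi function. Its degree $n^2\deg\psi$ is divisible by $3M$. The vertices with $3\nmid e$ lie over the corners, and those over $\pm n$ have $e=1$. Finally $|A|=(|A_0|-1)\deg\psi+3$. Hence $(\beta,A)$ is a marked Belyi function defined over $k$.

Let $\tau\neq\iota$, and extend it to $\s\in\GQ$. If $\s\notin\mathcal G$, then $\s(A)$ contains the whole preimage under $\varphi^\s$ of two adjacent vertices of $\lambda$, so the conjugate is tight. If $\s\in\mathcal G$, then $\varphi^\s=\varphi$. The points $\tau(a),\tau(a')$ are joined by an edge of $T_\psi$, which is an edge for $\beta$, so the conjugate is again tight.

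\emph{Step 4: sparseness.} Consider a loop of length $\leq R$ based at a point $x$.

If $\varphi(x)$ is within $2R$ of a point $q\in A_0$, take the disc of radius $3R$ around $q$. It contains neither $b_0,b_1$ nor another point of $A_0$. Its preimage is a disjoint union of discs, each containing one point of $A$, and one of them contains the loop.

If $\varphi(x)$ is at distance $>2R$ from $A_0\cup\{b_0\}$, the disc of radius $R$ around it is an embedded flat disc missing $A_0,b_0,b_1$. We conclude in the same way.

In the remaining case, let $\Omega$ be the flat disc of radius $3R$ around $b_0$. It misses $A_0$. Its preimage is a disc, since $\varphi$ is a polynomial whose finite critical values lie in $\Omega$. View $\Omega$ inside the Euclidean plane, and extend $\varphi^{-1}(\Omega)\to\Omega$ to a covering of the plane with no further branching. This covering is complete, simply connected and flat with cone angles $\geq2\pi$, hence CAT(0). Distinct edges of $T_\psi$ meet at angles $\geq 2\pi$, so the arcs of $T_\psi$ are geodesics, and $a,a'$ are at distance $>2R$. The open ball of radius $R$ around $x$ is convex and lies in $\varphi^{-1}(\Omega)$. It contains the loop and at most one of $a,a'$.
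\end{proof}

\section{Dehn filling with a universal constant}\label{dehn}

In this section $\Ga$ is a group acting properly by isometries on a proper CAT($-1$) space $Z$, and $\HH$ is a $\Ga$-invariant family of pairwise disjoint closed horoballs. We write $H=\{h_H\geq0\}$, where $-h_H$ is a Busemann function, and we call $h_H$ the \emph{depth}. For each $H\in\HH$ we are given a subgroup $N_H$ of the stabilizer $\Ga_H$, with $\gamma N_H\gamma^{-1}=N_{\gamma H}$ for all $\gamma\in\Ga$. Let $N$ be the normal subgroup generated by all the $N_H$.

\begin{lem}\label{area}
Assume that, for each $H$, every nontrivial element of $N_H$ moves every point of depth $0$ by at least $2\pi$. Then
\begin{enumerate}
\item $N\cap\Ga_H=N_H$ for every $H\in\HH$;
\item if $g\in N$, $o\in Z$, and the segment $[o,go]$ meets no $H\in\HH$, then $g=1$.
\end{enumerate}
\end{lem}

\begin{proof}
For $g\in N$ let $|g|$ be the least number of factors from $\bigcup N_H$ needed to write $g$. Take a counterexample $g$ to (1) or (2) with $m=|g|\geq1$ minimal, and write $g=n_1\cdots n_m$ with $n_i\in N_{H_i}$. In case (1) we have $g\in\Ga_{H_0}\setminus N_{H_0}$ for some $H_0$, and we choose $o\in H_0$.

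For each $\gamma\in\Ga$ attach to $Z$ a ray at $\gamma o$, and call its end $\xi_\gamma$. The enlarged space is CAT($-1$), and the horoballs extend to disjoint horoballs in it. The geodesic from $\xi_1$ to $\xi_g$ meets none of them, except $H_0$ in case (1).

Let $S$ be a closed disc with $m$ interior punctures and one boundary puncture. Send the standard generators of $\pi_1(S)$ to $n_1,\dots,n_m$. Label the ideal vertices of the universal covering $\tilde S$ equivariantly: the vertex fixed by the $i$-th generator is labelled by the centre of $H_i$, and the ends of the base boundary line $\ell$ by $\xi_1$ and $\xi_g$. We claim:
\begin{itemize}
\item[(a)] the two ends of a lift of an essential simple arc between punctures have different labels;
\item[(b)] in case (1), if a lift of a simple arc goes from an interior puncture to $\ell$, its initial label is not the centre of $H_0$.
\end{itemize}
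Since $|g|=m$, the boundary of a subdisc with $j$ punctures is sent to an element $q$ with $|q|=j$. This proves (a) for an arc joining two distinct interior punctures, and for an arc from the boundary puncture to itself. For an arc from an interior puncture to the boundary puncture (a) is obvious. Consider an arc from an interior puncture to itself, enclosing $j$ other punctures, where $1\leq j<m$. If both labels are the centre of $H$, the enclosed disc gives $q\in N\cap\Ga_H$ with $|q|<m$, so $q\in N_H$ by minimality. A slightly larger disc has $j+1\geq 2$ punctures and its boundary is sent into $N_H$, a contradiction. If (b) failed, we could write $g=ng'$ with $n\in N_{H_0}$ and $|g'|<m$. Then $g'\in N_{H_0}$ by minimality, again a contradiction.

Decompose $S$ into $2m-1$ ideal triangles. By (a), the labels of each triangle of $\tilde S$ span an ideal geodesic triangle in our space. Parametrize its sides isometrically by those of an ideal triangle of the hyperbolic plane, respecting the Busemann functions at the three vertices. By the CAT($-1$) inequality this parametrization does not increase distances. Gluing the hyperbolic triangles accordingly, we get a hyperbolic metric on $S$, with geodesic boundary and area $(2m-1)\pi$. We also get an equivariant $1$-Lipschitz map $\phi$, defined on the union of the edges of $\tilde S$.

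Let $c$ be a vertex labelled by the centre of $H$. On the edges ending at $c$ the function $h_H\circ\phi$ is the depth function $h_c$ of a horodisc at $c$, and it is invariant under the stabilizer of $c$. Hence the interior punctures are cusps, and the metric is complete.

For large $t$ the horodiscs $\{h_c\geq t\}$ are pairwise disjoint and miss $\partial\tilde S$. Decrease $t$ until the first tangency occurs, at $t=t_0$. The perpendicular through the point of tangency projects to a simple arc. Suppose that two horodiscs touch. By (a) they correspond to distinct, hence disjoint, horoballs of $\HH$. Comparing the distance of two points of depth $T\to\infty$, chosen on edges, with that of their images, we get $2T\leq2(T-t_0)+o(1)$. Suppose that a horodisc touches the boundary, say at $x\in\ell$. Then $\phi(x)$ is outside the corresponding horoball, by (b) or by the hypothesis of (2), and $T\leq T-t_0+o(1)$. In both cases $t_0\leq0$.

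So the $m$ cusp neighbourhoods $\{h_c>0\}$ are embedded and disjoint in $S$. The area of each one equals the length of its boundary horocycle. This length is at least $d(\phi(x),n\phi(x))$, where $x$ is the point of depth $0$ on an edge ending at $c$, and $n\in N_H$ is conjugate to some $n_i\neq1$. The point $\phi(x)$ lies in $Z$: if the edge ends at $\xi_\gamma$, then $\gamma o\notin H$, again by (b) or by the hypothesis of (2). Hence each area is at least $2\pi$, and $2\pi m\leq(2m-1)\pi$, which is absurd.
\end{proof}

\begin{prop}\label{filling}
There is a universal constant $C$ with the following property. Assume that $\HH$ consists of finitely many orbits, that $\Ga$ acts cocompactly on the complement of the open horoballs, and that for each $H\in\HH$
$$d(z,nz)\geq C\quad\text{whenever } n\in N_H\setminus\{1\}\text{ and } 0\leq h_H(z)\leq C.\leqno(*)$$
Then each $\Ga_H/N_H$ embeds in $\Ga/N$. If all the groups $\Ga_H/N_H$ are hyperbolic (possibly finite), then $\Ga/N$ is hyperbolic.
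\end{prop}

\begin{proof}
Fix $\delta\geq1$ such that all CAT($-1$) spaces satisfy Gromov's four point condition with constant $\delta/2$. Put $r=10^8\delta$ and $C=10r$. Lemma \ref{area} applies to the smaller horoballs $\{h_H\geq C\}$, and gives the first assertion.

We show that the proper geodesic space $\bar Z=Z/N$ is hyperbolic. By Gromov's local-to-global theorem, in the form of \cite[Theorem A.1]{coulon}, it suffices to check two conditions: the balls of radius $r$ satisfy the four point condition with constant $\delta$, and $\pi_1(\bar Z)$ is normally generated by loops of diameter $\leq10^{-5}r$. The second one holds because $Z$ is simply connected and each element of $N_H$ moves some deep point of $H$ by less than $1$.

For the first one, let $z\in Z$. Only the elements of $N$ moving $z$ by at most $4r$ affect the distances in the image of the ball $B(z,r)$. If $h_H(z)\leq5r$ for all $H$, these elements are trivial by Lemma \ref{area}(2), and the ball embeds isometrically in $\bar Z$. If $h_H(z)>5r$, they preserve $H$, so they lie in $N_H$ by Lemma \ref{area}(1). The image of the ball is then isometric to a subset of $H/N_H$.

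On $H$ put $(x|y)=\frac12\bigl(d(x,y)+h_H(x)+h_H(y)\bigr)$. Letting the base point of the Gromov product tend to the centre of $H$, we find
$$(x|w)\leq\max\{(x|y),(y|w)\}+\delta/2 .$$
The same inequality holds in $H/N_H$: fix a lift of $y$, and take the lifts of $x$ and $w$ closest to it. As in the usual change of base point, it implies the four point condition with constant $\delta$. Thus $\bar Z$ is hyperbolic.

The group $\Ga/N$ acts properly on $\bar Z$. The images $H/N_H$ form a family of disjoint horoballs with stabilizers $\Ga_H/N_H$, and the action is cocompact outside their interiors. Those with finite stabilizer have compact boundary and may be cut off. So $\Ga/N$ is hyperbolic relative to the infinite groups $\Ga_H/N_H$, by Gromov's definition (see \cite{hruska}). A group which is hyperbolic relative to finitely many hyperbolic subgroups is hyperbolic \cite[Corollary 2.41]{osin1}.
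\end{proof}

\section{The group associated to a marked Belyi function}\label{group}

Let $Y$ be the blow up of $\PP^2$ in four rational points in general position, and let $f\colon Y\to\PP^1$ be the pencil of conics through them. The exceptional curves $E_0,\dots,E_3$ are sections, and we take their cross ratio as coordinate on the base. The singular fibres lie over $0,1,\infty$. Each consists of two lines, and each of these six lines meets two of the sections.

Let $(\beta,A)$ be a marked Belyi function of degree $d$, and let $f_\beta\colon Y_\beta\to\PP^1$ be the pull back of $f$ by $\beta$. It has four sections $S_0,\dots,S_3$, of self-intersection $-d$. The fibre over $b\in V$ has two components $F_b,F_b'$, where $F_b$ is the one which meets $S_0$. At their common point $Y_\beta$ has a singularity of type $A_{e(b)-1}$, and elsewhere it is smooth.

Let $U\subset Y_\beta$ be the complement of all these curves. Denote by $t_j,x_b,x_b'$ meridians of $S_j,F_b,F_b'$. We take $t_0$ and the $x_b$ in a tubular neighbourhood of $S_0$, so that $t_0$ commutes with every $x_b$. Put $\nu(b)=3$ for $b\in A$, and $\nu(b)=1$ for $b\in V\setminus A$.

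\begin{df}\label{defG}
Given an integer $M\geq1$ and distinct primes $\ell_1,\ell_2,\ell_3>3M$, set
\begin{align*}
\Ga&=\pi_1(U)\big/\langle\!\langle\, x_b^{\nu(b)},\ (x_b')^{\nu(b)}\ \ (b\in V)\,\rangle\!\rangle,\\
G(\beta,A)&=\Ga\big/\langle\!\langle\, x_bt_0^M\ \ (b\in A),\quad t_1^{\ell_1},\ t_2^{\ell_2},\ t_3^{\ell_3}\,\rangle\!\rangle .
\end{align*}
\end{df}

Observe that $t_0^{3M}=1$ in $G(\beta,A)$.

\begin{prop}\label{collapse}
If $(\beta,A)$ is tight, then $G=G(\beta,A)$ is trivial.
\end{prop}

\begin{proof}
Let $T^*$ be the intersection of $U$ with a tubular neighbourhood of $S_0$. We take base points in $T^*$ and move them only inside $T^*$. The image of $\pi_1(T^*)$ in $G$ is generated by $t_0$. For $b\in A$, every meridian of $F_b$ in $T^*$ has the same image $z:=t_0^{-M}$. Let $\Pi$ be the fundamental group of a fibre of $U\to\PP^1\setminus V$, which is a sphere with four punctures. Since $\Pi$ and $\pi_1(T^*)$ generate $\pi_1(U)$, and $t_0\in\Pi$, the group $\Pi$ surjects onto $G$.

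Let $b,b'\in A$ be joined by an edge, and take the fibre over an interior point of this edge. Its four punctures lie on a circle. Let $Q,Q'$ be regular neighbourhoods of the two arcs of this circle which join the puncture $S_0$ to its neighbours. They are pairs of pants, and together their fundamental groups generate $\Pi$. When the cross ratio moves to the two ends of its real interval, the vanishing cycles are $\partial Q$ and $\partial Q'$. So, with a suitable labelling, $Q$ specializes to $F_b$ and $Q'$ specializes to $F_{b'}$. Hence $x_b$ commutes with $\pi_1(Q)$, and $x_{b'}$ commutes with $\pi_1(Q')$. Both have image $z$, so $z$ is central in $G$.

Now take $c\in A$ with $e(c)=1$, and a fibre near $c$. Let $S_i,S_j$ be the sections which meet $F_c'$; then $i,j\neq0$. Choose meridians in this fibre so that the vanishing cycle is $\gamma=t_it_j$. The surface $Y_\beta$ is smooth at the node, so $x_c'=x_c\gamma^{\pm1}$, for a meridian $x_c'$ which commutes with $t_i$ and $t_j$. As $x_c$ is central in $G$, the element $\gamma$ commutes with $t_i$, and $\gamma^3=1$. Thus $t_i$ and $t_j$ commute, and $t_i^3=t_j^{-3}$. Since $\ell_i,\ell_j$ are distinct primes $>3$, this forces $t_i=t_j=1$. The two remaining generators of $\Pi$ are then mutually inverse, and their orders are coprime. Hence $G=1$.
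\end{proof}

\section{Branched coverings of Picard's ball quotient}\label{ball}

Let $\BB$ be the complex hyperbolic plane, with sectional curvature in $[-4,-1]$. We use the following theorem of Picard, which is the case of the weights $(\frac13,\frac13,\frac13,\frac13,\frac23)$ in \cite{dm}. There is a lattice $\Lambda\subset PU(2,1)$ such that $\BB/\Lambda$ is the orbifold $Y\setminus\bigcup E_j$, with multiplicity $3$ along the six lines and local group $(\Z/3)^2$ at the three nodes. The curves $E_j$ correspond to the four cusps.

\begin{prop}\label{hyperbolic}
There are integers $R,M\geq1$ such that the following holds for every $R$-sparse marked Belyi function of degree divisible by $3M$, and for all distinct primes $\ell_j>3M$. The group $G(\beta,A)$ is infinite and hyperbolic, and it contains an element of order $\ell_1$.
\end{prop}

\begin{proof}
\emph{Step 1: the constants.} Fix tubular neighbourhoods of the $E_j$, fibred by $f$. Fix a $\Lambda$-invariant family of disjoint closed horoballs at the cusps, whose images lie in these neighbourhoods. Let $C$ be as in Proposition \ref{filling}.

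A meridian of $E_j$ gives a central element of infinite order in the stabilizer of a horoball, namely a vertical Heisenberg translation. Choose $M$ so that, for each $j$, its powers with exponent $|m|\geq M$ move all the points of depth in $[0,C]$ by at least $3C$.

The map $f$ is a holomorphic map from the orbifold $\BB/\Lambda$ to the flat orbifold $\PP^1$ with multiplicities $(3,3,3)$. It is therefore Lipschitz on compact sets. Choose $R$ so that each path of length $\leq C$ in the region of depth in $[0,2C]$ has an image of length $\leq R$. These choices do not depend on $(\beta,A)$.

\emph{Step 2: a CAT($-1$) space.} We give $Y_\beta\setminus\bigcup S_j$ an orbifold structure. For $b\in V$ write $e=e(b)$ and $\nu=\nu(b)$. Then $\kappa=e\nu/3$ is an integer, by the definition of a marking. Over a node of $f$ choose ball coordinates $(u,v)$ in which the local group acts diagonally. Then $u^3,v^3$ are local coordinates on $Y$, and $Y_\beta$ is locally isomorphic to $\{w^e=u^3v^3\}$. Put
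$$u=s^\kappa,\qquad v=t^\kappa,\qquad w=(st)^\nu .$$
This presents $Y_\beta$ locally as the quotient of a domain in the $(s,t)$-plane by the group $\{(\zeta,\zeta')\in\mu_{e\nu}^2\mid(\zeta\zeta')^\nu=1\}$, with multiplicity $\nu$ along $F_b$ and $F_b'$. At the other points of these curves we only substitute $u=s^\kappa$. The orbifold thus obtained has fundamental group $\Ga$ and maps to $\BB/\Lambda$. We give it the pull back length metric, which is complete.

A covering of a complete CAT($-1$) space, totally branched along a closed convex subset, is CAT($-1$) (\cite[4.4]{gromov}, \cite[\S2]{allcock}). Apply this to a small ball of $\BB$ and the branch locus $\{u=0\}$. Then apply it again with branch locus $\{v=0\}$, which is convex in the first covering, being the fixed set of the isometry $v\mapsto-v$. It follows that our orbifold is locally CAT($-1$). By the Cartan--Hadamard theorem for orbifolds \cite[III.$\mathcal G$.2.15]{bh}, it is the quotient of a proper CAT($-1$) space $Z$ by a proper action of $\Ga$. There is a map $Z\to\BB$ which preserves lengths of paths and is equivariant for the natural homomorphism $\Ga\to\Lambda$.

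\emph{Step 3: the cusps.} Let $\HH$ be the set of connected components of the preimages of our horoballs. A mirror of $\Lambda$ which meets one of these horoballs passes through its centre. Hence the rays towards the centre lift uniquely to each component $H$. Any two lifted rays in $H$ are asymptotic, since paths in a horosphere shrink exponentially along the rays. So $H$ is a horoball of $Z$, and its depth function is pulled back from $\BB$. There are four orbits of horoballs, and $\Ga$ is cocompact outside their interiors.

Since $H$ is convex, $\Ga_H$ is the orbifold fundamental group of $H/\Ga_H$. The cusp neighbourhoods and the punctured tubular neighbourhoods of $S_j$ are two cofinal systems, each of constant homotopy type. So $\Ga_H$ is the orbifold group of a punctured tubular neighbourhood, that is
$$P_j=\Bigl\langle\, t_j,\ y_b\ (b\in V)\ \Big|\ t_j\text{ central},\ \ y_b^{\nu(b)}=1,\ \ \prod y_b=t_j^{\,d}\,\Bigr\rangle .$$
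Here $y_b$ is a meridian of the component over $b$ which meets $S_j$; for $j=0$ it is $x_b$.

For $j\geq1$ put $N_j=\langle t_j^{\ell_j}\rangle$. Since $3M\mid d$ and $3\mid|A|$, there is a homomorphism
$$\chi\colon P_0\to\Z/3M,\qquad t_0\mapsto1,\qquad x_b\mapsto-M\ \ (b\in A).$$
Its kernel $N_0$ is normally generated by the elements $x_bt_0^M$, $b\in A$. Thus the conjugates of $N_0,\dots,N_3$ form a family as in section \ref{dehn}, with $\Ga/N=G(\beta,A)$.

\emph{Step 4: condition $(*)$.} For $j\geq1$ it follows from $\ell_j>M$, because $Z\to\BB$ does not increase distances.

Let $\gamma\in N_0$ move a point $z\in H$ of depth $\leq C$ by less than $C$. The segment $[z,\gamma z]$ lies in $H$, at depth $\leq2C$. The metrics on $Y_\beta$ and on the source of $\beta$ are both pull backs, so $f_\beta$ projects this segment to a loop of length $\leq R$. By sparseness the loop lies in a simply connected open set $\Omega$ containing at most one point of $A$. Over $\Omega$ the punctured tubular neighbourhood of $S_0$ is a product. Its orbifold group is generated by $t_0$ and at most one $x_b$ with $b\in A$.

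Hence $\gamma$ is conjugate in $P_0$ to an element $x_b^it_0^m$, and $m\equiv iM\pmod{3M}$ because $\chi(\gamma)=0$. Now $\gamma^3=t_0^{3m}$ moves $z$ by less than $3C$, so $|3m|<M$. Since $M\mid m$, we get $m=0$. Then $3\mid i$ and $\gamma=1$, as required.

Finally, $P_0/N_0$ is finite. For $j\geq1$ the element $t_j$ has infinite order in $P_j$. So $P_j/N_j$ is a central extension, with kernel $\Z/\ell_j$, of the group of a sphere with $|A|\geq6$ cone points of order $3$. This is a cocompact Fuchsian group, hence $P_j/N_j$ is infinite and hyperbolic. Proposition \ref{filling} gives all the assertions.
\end{proof}

\section{Surfaces with prescribed fundamental groups}\label{proofs}

It remains to pass from orbifolds to surfaces. That this is possible is known (see \cite{simpson}). We give the argument because we have to keep the field of definition.

\begin{lem}\label{lefschetz}
Let $W$ be a geometrically integral projective variety of dimension $\geq3$ over a number field $k$. Let $W^0$ be a smooth open subset whose complement has codimension $\geq3$. Then there is a surface $X$ over $k$ with $\pi_1(X_\tau)\cong\pi_1(W^0_\tau)$ for all $\tau$. If $W=W^0$, we can take $X$ with ample canonical bundle.
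\end{lem}

\begin{proof}
In any projective embedding, a general linear section of dimension $2$ is smooth and contained in $W^0$. By the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, 1.2]{gm}, it is connected and has the same fundamental group as $W^0$. For each $\tau$ this holds on a dense Zariski open subset of the Grassmannian, and the intersection of these subsets has rational points. For the last assertion use a sufficiently high Veronese embedding and adjunction.
\end{proof}

\begin{lem}\label{orbifold}
Let $S$ be a surface over $k$, and let $D=\sum D_i$ be a normal crossing divisor, with each $D_i$ smooth and defined over $k$. Let $n_i\geq1$ be integers. There is a surface $X$ over $k$ such that, for every $\tau$, the group $\pi_1(X_\tau)$ is obtained from $\pi_1((S\setminus D)_\tau)$ by killing, for all $i$, the $n_i$-th powers of the meridians of the components of $D_i$.
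\end{lem}

\begin{proof}
With variables $x_1,x_2,y_1,y_2$ of degree one, put
$$W_i=\operatorname{Proj}_S\bigoplus_{I,J\in\N^2}\hol_S\bigl(\lfloor|I|/n_i\rfloor D_i\bigr)\,x^Iy^J .$$
Let $g_i$ be a local equation of $D_i$. The substitution $x=s\,x'$ identifies $W_i$ locally with the quotient of $\{s^{n_i}=g_i\}\times\PP^3$ by $\mu_{n_i}$, acting by $(s,x',y)\mapsto(\zeta s,\zeta^{-1}x',y)$. The action is free outside $\{s=x'=0\}\cup\{s=y=0\}$, which has codimension $3$.

Let $W$ be the fibre product of the $W_i$ over $S$. Since $D$ has normal crossings, $W$ is locally the quotient of a smooth variety by an action of $\prod\mu_{n_i}$ which is free outside codimension $3$. Let $W^0$ be the image of the free locus. It contains the product of $S\setminus D$ with a power of $\PP^3$. The complement of this product consists of divisors dominating the components of $D$, and $g_i$ vanishes to order $n_i$ along those over $D_i$. Hence $\pi_1(W^0_\tau)$ is the required group, and Lemma \ref{lefschetz} applies.
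\end{proof}

We now fix $R,M$ as in Proposition \ref{hyperbolic}, and then $L$ as in Proposition \ref{switch}.

\begin{teo}\label{oneplace}
Let $k\neq\Q$ be a number field with $L\subset k\subset\R$. There are surfaces $X^{(1)},X^{(2)},\dots$ over $k$ such that $X^{(i)}_\tau$ is simply connected for every embedding $\tau\neq\iota$, while the groups $G_i=\pi_1(X^{(i)}_\iota)$ are infinite, hyperbolic, pairwise non isomorphic, and without nontrivial finite quotients.
\end{teo}

\begin{proof}
Take $(\beta,A)$ from Proposition \ref{switch}, and distinct primes $\ell_j>3M$. Resolve minimally the singularities of $Y_\beta$. For each $b\in A$ blow up $M$ times the point of $S_0$ over $b$, always on the strict transform of $S_0$. The successive exceptional curves have meridians $x_bt_0,\ x_bt_0^2,\dots,x_bt_0^M$. We get a surface over $k$ in which the complement of $U$ has normal crossings, and in which distinct boundary components that are conjugate over $k$ are disjoint.

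Assign the integer $\nu(b)$ to $F_b$ and $F_b'$, the integer $3M$ to $S_0$, and $\ell_j$ to $S_j$ for $j\geq1$. Assign $1$ to the last exceptional curve over each $b\in A$, and $9M\cdot d!$ to all the other exceptional curves. The latter impose no new relation in $G(\beta,A)$. Indeed their meridians either have order dividing $3M$, or lie in the image of a local group of order $e(b)\nu(b)^2$. So Lemma \ref{orbifold} gives a surface $X$ over $k$ with
$$\pi_1(X_\tau)\cong G(\beta^\tau,A^\tau)\qquad\text{for all }\tau .$$

By Proposition \ref{collapse} this group is trivial for $\tau\neq\iota$. By Proposition \ref{hyperbolic}, for $\tau=\iota$ it is infinite and hyperbolic, and it has an element of order $\ell_1$. The profinite completion is the algebraic fundamental group, which is independent of $\tau$. It is therefore trivial, since $k\neq\Q$. A hyperbolic group has only finitely many conjugacy classes of elements of finite order, so increasing $\ell_1$ yields infinitely many isomorphism types.
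\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $F\subset\bar{\Q}$ be a Galois number field containing $L$, $\sqrt2$ and all the conjugates of $K$. Apply Theorem \ref{oneplace} to $k=F\cap\R$; this defines the groups $G_i$. For each place $v$ with $i(v)>0$ choose an embedding $\tau_v\colon K\to F$ representing it.

If $v$ is real, view $k$ as an extension of $K$ through $\tau_v$, and let $W^v$ be the Weil restriction of $X^{(i(v))}$ from $k$ to $K$. Then $W^v_\tau$ is the product of the surfaces $X^{(i(v))}_{\tau'}$, over the embeddings $\tau'$ of $k$ with $\tau'\circ\tau_v=\tau$. The factor $\tau'=\iota$ occurs exactly when $\tau=\tau_v$.

If $v$ is complex, extend scalars from $k$ to $F$, and let $W^v$ be the Weil restriction from $F$ to $K$ through $\tau_v$. The embeddings of $F$ which extend $\iota$ are the inclusion and its complex conjugate. They lie over the two distinct embeddings $\tau_v$ and $\bar\tau_v$ of $K$.

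In both cases $W^v$ is a smooth projective variety over $K$, with fundamental group $G_{i(v)}$ at $v$, and simply connected at all the other places. We conclude by applying Lemma \ref{lefschetz} to $\PP^3\times\prod_vW^v$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{each} and \ref{patterns}]
If $\s\neq1,\gc$, there is a number field $K\subset\bar{\Q}$ on which $\s$ differs from both $1$ and $\gc$. Then $1$ and $\s$ define different places of $K$, and we prescribe $G_0$ at the first and $G_1$ at the second. This proves Theorem \ref{each}.

The conditions in Theorem \ref{patterns} are necessary, because $X$ is defined over a number field and $X^{\gc\s}$ is homeomorphic to $X^\s$. Conversely, a partition of $\GQ$ into open sets is finite, and it is pulled back from $\Gal(K/\Q)$ for some Galois number field $K$. If its parts are stable under left multiplication by $\gc$, it comes from a partition of the archimedean places of $K$. We assign different indices to different parts, with the index $0$ on $\Sigma$ and only there in case (1), and apply Theorem \ref{main}.
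\end{proof}

\begin{proof}[Proof of Corollary \ref{moduli}]
The fundamental group is constant on each component, and $\s$ sends the component of $X$ to that of $X^\s$. So the first assertion follows from Theorem \ref{each}. The kernel of the action in the second assertion is then a normal subgroup contained in $\{1,\gc\}$. It is trivial, since $\gc$ is not central.
\end{proof}

\begin{oss}
Let $W$ be any smooth projective geometrically connected variety over $K$. Adding it as a factor in the proof of Theorem \ref{main}, we get a surface over $K$ with $\pi_1(X_v)\cong\pi_1(W_v)\times G_{i(v)}$ for all $v$.
\end{oss}

Our groups $G_i$ depend on the field $K$, and we do not know whether this dependence can be avoided.

\begin{Question}
Is there a single nontrivial group $G$ such that, for every $\s\neq1,\gc$, some simply connected surface $X$ has $\pi_1(X^\s)\cong G$?
\end{Question}

\end{document}
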